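\documentclass{amsart}
\usepackage{amssymb,enumerate,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Cont}{\operatorname{Cont}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{quest}{Question}

\title{Weinstein Structures in Families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Eliashberg's existence theorem for Weinstein structures holds with any number of parameters. If \(W\) has dimension \(2n\geq 6\) and \((W,\partial W)\) is \((n-1)\)-connected, then every smooth \(W\)-bundle over a compact manifold with a fiberwise almost complex structure has a fiberwise Weinstein structure in the same formal class. We apply this to show that every spherical family of diffeomorphisms of \(S^{2n-1}\) which comes from a family of concordances is homotopic to a family of contactomorphisms of the standard contact sphere.
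\end{abstract}

\maketitle

\section{Introduction}

In 1990, Eliashberg proved in \cite{El} that a compact almost complex manifold \(W\) of dimension \(2n\geq 6\) has a Weinstein structure, and in fact a Stein structure, whenever it can be built from handles of index at most \(n\). The last condition is equivalent to \((W,\partial W)\) being \((n-1)\)-connected. The one-parameter theory came two decades later. Using Murphy's \(h\)-principle for loose Legendrians \cite{Mu}, Cieliebak and Eliashberg showed in \cite{CE} that formally homotopic \emph{flexible} Weinstein structures are homotopic, and that paths of functions of index at most \(n\) lift to paths of flexible structures. The behavior of families with more parameters is left as a conjecture in \cite{CE2}. By contrast, the existence theorem for contact structures holds with any number of parameters \cite{BEM}. This leaves the following existence problem, which to our knowledge has been open even for trivial bundles over \(S^2\).

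\begin{quest}
Let \(E\to B\) be a smooth bundle of almost complex manifolds, each of which satisfies the hypotheses of Eliashberg's theorem. Do the fibers carry a smooth family of Weinstein structures in the given formal class?
\end{quest}

There are two difficulties. One cannot simply repeat the handle attachments with parameters, because for some formal classes no family of Weinstein structures with Morse potentials exists (Remark \ref{no-Morse}). Also, for a nontrivial bundle the critical points of index above \(n\) have to be removed in all fibers at once, while classical parametrized handle trading \cite{Ig} requires \(\dim B\) to be small compared with \(n\).

A \emph{defining function} on \(W\) is a smooth function \(\phi\leq 0\) having \(\partial W\) as its regular zero level. A \emph{Weinstein structure} is a pair \((\lambda,\phi)\), where \(\phi\) is a defining function, \(d\lambda\) is symplectic, and the Liouville field \(X\) of \(\lambda\) satisfies \(d\phi(X)\geq\delta(|X|^2+|d\phi|^2)\) for some \(\delta>0\). The definition in \cite{CE}, which is designed for one parameter, also asks that \(\phi\) have only Morse and birth-death points. We allow arbitrary isolated critical points, as occur in generic families with many parameters. Our main result answers the question.

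\begin{thma}
Let \(W\) be a compact manifold of dimension \(2n\geq 6\) such that \((W,\partial W)\) is \((n-1)\)-connected. Let \(E\to B\) be a smooth \(W\)-bundle over a compact manifold of any dimension, and let \(J\) be a complex structure on its vertical tangent bundle. Then there is a smooth family of Weinstein structures \((\lambda_b,\phi_b)\) on the fibers such that the family \(d\lambda_b\) is homotopic, through families of nondegenerate \(2\)-forms, to one that tames \(J\). The structure on any one prescribed fiber can be taken to be Morse and flexible.
\end{thma}

In particular, every compact family of almost complex structures on \(W\) is homotopic to a family of Weinstein structures. Passing to the boundary produces families of contactomorphisms of fillable contact manifolds. Write \(\Cont(Y,\xi)\) for the contactomorphism group, and \(C(Y)\) for the group of concordances of \(Y\), that is, diffeomorphisms of \(Y\times[0,1]\) which are the identity near \(Y\times 0\). Restriction to \(Y\times 1\) gives a map \(C(Y)\to\Diff(Y)\).

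\begin{thmb}
For all \(n\geq 3\) and \(k\geq 0\), the image of
\[\pi_k\Cont(S^{2n-1},\xi_{\mathrm{std}})\to\pi_k\Diff(S^{2n-1})\]
contains the image of \(\pi_kC(S^{2n-1})\).
\end{thmb}

Eliashberg and Kragh have announced a construction of nontrivial families of contactomorphisms of high-dimensional spheres from stable \(h\)-cobordism theory. Theorem B involves no stable range, and it applies for instance to Watanabe's graph classes (Corollary \ref{graphs}).

\subsection*{Overview of the paper}
In Section \ref{sec:two} we prove a selection lemma, which turns local choices that can be made disjoint into a global system of choices. In Section \ref{sec:three} we use it to construct a fiberwise defining function whose critical points have at least \(n\) positive directions and are compatible with \(J\). In Section \ref{sec:four} we build a Weinstein structure near the critical set, and in Section \ref{sec:five} we extend it level by level to prove Theorem A. Section \ref{sec:six} contains the applications to contactomorphisms.

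\section{Complexes of Disjoint Choices}\label{sec:two}

By doubling we may assume that \(B\) is closed. We write \(b_0\) for the prescribed point of Theorem A. Forms, vector fields, critical points and Hessians on \(E\) are always taken along the fibers. A submanifold of \(E\) is required to submerse to \(B\), and its dimension is that of its fibers. ``Near \(A\)'' means on some neighborhood of \(A\) in the total space.

The next lemma is a variant of the flag complex argument of Galatius and Randal-Williams \cite[Theorem 6.2]{GRW}. Taylor \cite{Ta} uses a complex of disjoint overtwisted disks in a similar way to obtain families of contact structures.

\begin{lemma}\label{selection}
Let \(\cV\) be a set, and for each \(b\in B\) let \(\cX_b\) be a contractible simplicial complex with vertices in \(\cV\). Suppose that \(\{b:\sigma\in\cX_b\}\) is open for every finite \(\sigma\subset\cV\). Then there are a finite set \(\cV_0\subset\cV\) and compact sets \(B_v\), \(v\in\cV_0\), whose interiors cover \(B\), such that \(\{v:b\in B_v\}\) is a simplex of \(\cX_b\) for all \(b\).
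\end{lemma}

\begin{proof}
Consider finite collections \(Y\) of pairs \((N,F)\), where \(N\subset B\) is compact and \(F\) is a finite complex contained in \(\cX_b\) for all \(b\in N\). Let \(Y_b\) be the union of those \(F\) for which \(b\in N\). Then \(Y_{b'}\subset Y_b\) for \(b'\) near \(b\).

Let \(Y^{-1}\) be empty. Given \(Y^{j-1}\), choose for each \(b\) a nonempty finite complex \(F_b\subset\cX_b\) which contains \(Y^{j-1}_b\) and in which it is null-homotopic. Choose a compact neighborhood \(N_b\) of \(b\) on which \(Y^{j-1}_{b'}\subset Y^{j-1}_b\) and \(F_b\subset\cX_{b'}\). Let \(Y^j\) consist of finitely many pairs \((N_b,F_b)\) such that the interiors of the \(N_b\) cover \(B\).

Triangulate \(B\) so that for each \(j\leq\dim B\), every simplex lies in one of the sets \(N\) of \(Y^j\). By induction over the skeleta we obtain a continuous map \(s\) with \(s(b)\in|Y^j_b|\) on the \(j\)-skeleton. Indeed, the boundary of a \(j\)-simplex in \(N_b\) is mapped to \(|Y^{j-1}_b|\), so it can be filled in \(|F_b|\). Let \(\cV_0\) be the set of all vertices used, and let \(B_v\) be the set where the barycentric coordinate \(s_v\) is at least \(1/(2|\cV_0|)\).
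\end{proof}

\section{Simplifying the Critical Set}\label{sec:three}

Let \(\phi\) be a fiberwise defining function on \(E\), with critical set \(\Sigma\). For \(x\in\Sigma\) let \(\nu(x)\) be the number of positive eigenvalues of the Hessian. The sets \(\Sigma_m=\{\nu\leq m\}\) are compact. A \emph{top} of a function is a critical point with \(\nu=0\).

We call \(\phi\) \emph{tame} if it has finitely many critical points in each fiber. Germs with infinite Milnor number form a set of infinite codimension \cite{To}. So by jet transversality \(\phi\) can be made tame by a small perturbation, relative to a closed set near which it is already tame.

We begin with two lemmas on regularized maxima. Fix a smooth function \(\theta\) which is \(0\) on \((-\infty,-1]\), is \(1\) on \([1,\infty)\), and has positive derivative in between. Given \(\eta>0\), \(\tau\in\R\) and functions \(u,w\), consider
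\[F=u+\mu(w-u),\qquad\text{where }\mu'(v)=\theta((v-\tau)/\eta).\]

\begin{lemma}\label{max}
Let \(x_i\) be a top of such a function \(F_i\), where \(\eta_i\to0\), \(\tau_i\to\tau\) and \(x_i\to x\). After passing to a subsequence, one of the following holds.
\begin{enumerate}[(a)]
\item \(x\) is a top of \(u\), \(u(x)+\tau\geq w(x)\), and \(\Hess F_i(x_i)\geq\Hess u(x)-o(1)\).
\item \(x\) is a top of \(w\).
\item \(x\) is critical for both \(u\) and \(w\), and a convex combination of their Hessians is negative semidefinite.
\end{enumerate}
\end{lemma}

\begin{proof}
In local coordinates \(dF=(1-\mu')du+\mu'dw\) and
\[\Hess F=(1-\mu')\Hess u+\mu'\Hess w+\mu''(dw-du)^2,\qquad \mu''\geq 0.\]
If \(du(x)=dw(x)\), then both vanish and (c) holds. Otherwise \(\Hess F_i(x_i)\leq0\) forces \(\mu_i''=\theta'/\eta_i\) to stay bounded at \(x_i\). Along a subsequence \(\mu_i'\) then tends to \(0\) or to \(1\), which gives (a) or (b).
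\end{proof}

\begin{lemma}\label{ramps}
Let \(Z\) be a manifold submersing to \(B\), let \(\psi<T\) be smooth functions on \(Z\), and let \(K\subset Z\) be compact. Suppose that each \(x\in K\) is joined in its fiber, by a path on which \(T>\psi(x)\), to a point where \(\psi>\psi(x)\). Then \(K\) has an open neighborhood \(N\) with the following property. For every \(\epsilon>0\) there is a function \(\tilde\psi\), with \(\psi\leq\tilde\psi<T\) and equal to \(\psi\) outside a compact set, such that each top \(\tilde x\) of \(\tilde\psi\) is within \(\epsilon\) of a top \(x\notin N\) of \(\psi\) with \(\Hess\tilde\psi(\tilde x)\geq\Hess\psi(x)-\epsilon\).
\end{lemma}

\begin{proof}
Take the path from \(x\) to be an embedded arc, and extend it slightly beyond \(x\). Choose coordinates \((b,s,u)\) near it, with \(x\) at the origin and the arc given by \(b=u=0\), \(|s|\leq1\). Choose \(g(s)\) with \(g'>0\) such that \(g(0)>\psi(x)\), \(g<T\) on the arc, and \(g<\psi\) at its two ends. For large \(R\), the function \(\ell=g(s)-R(|u|^2+|b|^2)\) on a thin box around the arc is less than \(T\), less than \(\psi\) near the boundary of the box, and greater than \(\psi\) at \(x\). It has no critical points.

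By compactness there are finitely many such functions \(\ell_j\) and a number \(c>0\) such that \(N=\bigcup_j\{\ell_j>\psi+c\}\) contains \(K\). Replace \(\psi\) by \(\psi+\mu(\ell_1-\psi)\), where \(\tau=0\) and \(\mu=0\) on \((-\infty,-\eta]\). The result is within \(\eta\) of \(\max(\psi,\ell_1)\). Repeat this with \(\ell_2,\ell_3,\dots\), taking \(\eta\) sufficiently small each time. Only case (a) of Lemma \ref{max} can occur. So at step \(j\) each new top is close to a top of the previous function at which that function is at least \(\ell_j\), and the Hessian drops by an arbitrarily small amount. Tracing a top of the final function back through the steps gives the point \(x\).
\end{proof}

\begin{definition}
A \emph{tube of rank \(m\)} for \(\phi\) consists of a submanifold \(Z\) of codimension \(m\), smooth functions \(\psi<T\leq0\) on \(Z\), and a tubular neighborhood \(\{\psi(z)+|y|^2<T(z)\}\) of \(Z\) on which \(\phi=\psi(z)+|y|^2\). Here \(y\) lies in a Euclidean vector bundle over \(Z\).
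\end{definition}

Any \(\tilde\psi\) as in Lemma \ref{ramps} gives a modification
\begin{equation}\label{raise}
\tilde\phi=\phi+\chi\Big(\frac{|y|^2}{T-\psi}\Big)(\tilde\psi-\psi)
\end{equation}
with compact support in the tube. Here \(\chi\) decreases from \(1\) near \(0\) to \(0\) near \(1\), with slope so little steeper than \(-1\) that \(\tilde\phi\) is strictly increasing in \(|y|\). The critical points of \(\tilde\phi\) in the tube are those of \(\tilde\psi\). They have \(\nu\geq m\), with equality exactly at the tops of \(\tilde\psi\).

Every compact set \(K\subset\Sigma\) on which \(\nu=m\) lies in the base of a tube of rank \(m\). To see this, extend the positive eigenspaces over \(K\) to a smooth \(m\)-plane field on which the Hessian is positive, let \(Z\) be the locus where \(d\phi\) vanishes on this field, and apply the Morse lemma with parameters. We can arrange that \(T-\psi>r^2\) for a constant \(r>0\). For \(P\subset Z\), let \(P^+\) be the union of the closed \(y\)-disks of radius \(r\) over \(P\). A \emph{pond} is a closed disk \(P\) of codimension zero in a fiber \(Z_b\), on which \(\psi\) varies by less than \(r^2/2\).

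Suppose now that \(m<n\), that \(\phi\) is tame, and that \(\Sigma_{m-1}=\emptyset\). Fix a tube around \(K=\Sigma_m\). Let \(Q=[0,1]\times D^m_r\), with coordinates \((s,y)\). Its \emph{axis} is \(\{y=0\}\) and its \emph{side} is \(\{|y|=r\}\). A function \(f\) on an open subset of \(Q\) is \emph{radial} if \(y\cdot\partial_yf>0\) off the axis, and \(f(s,\cdot)\) has a nondegenerate minimum at the points of the axis.

\begin{definition}\label{outlet}
An \emph{outlet} of a pond \(P\subset Z_b\) is an embedding of \(Q\) in the interior of \(E_b\setminus\Sigma\) such that \(f=\phi|_Q\) is Morse and the following hold.
\begin{enumerate}[(1)]
\item Near \(s=0\) the embedding is \((s,y)\mapsto(\gamma(s),y)\), where \(\gamma\) is a curve in \(Z_b\) leaving \(P\) transversally at \(\gamma(0)\). Only the face \(s=0\) meets \(P^+\).
\item \(f\) is radial near \(\partial Q\), and \(f>\max_P\psi\) on the side and on the face \(s=1\).
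\item If \(m=n-1\), then \(f\) has no tops, and \(\partial_y^2f>0\) at each critical point of \(f\) on the axis.
\end{enumerate}
The pair \((P,Q)\) is a \emph{drain}. Two drains \((P,Q)\) and \((P',Q')\) are \emph{independent} if \(Q\) misses \(Q'\cup P'^+\) and \(Q'\) misses \(P^+\).
\end{definition}

A small generic perturbation of an outlet which preserves (1) is again an outlet, once its axis is recentered at the minima. We also use \emph{thin drains}, in which \(P\) is an embedded arc that continues smoothly as \(\gamma\). Then \(P^+\cup Q\) is an embedded \((m+1)\)-disk, which we call the \emph{sheet}. A finite set of thin drains is \emph{generic} if no outlet meets \(K_b^+\), and the sheets meet only along \(K_b^+\) and in finitely many transverse interior double points. Such double points can occur only when \(m=n-1\).

\begin{lemma}\label{new-drain}
Given a generic set of thin drains in \(E_b\) and a point \(x\in K_b\), there is a thin drain with \(x\in P\) which is independent of all of them, such that the enlarged set is generic.
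\end{lemma}

\begin{proof}
Let \(P\) be a short generic arc starting at \(x\). Then \(P^+\) misses the given outlets. Let \(h\) be a regular value of \(\phi_b\) slightly above \(\max_P\psi\), so that the boundary of the disk \(\gamma(0)^+\) lies in \(\{\phi>h\}\). Since \(\nu\geq m\) everywhere, a Morse perturbation of \(-\phi_b\) builds \(\{\phi_b\geq h\}\) from a collar of \(\partial W\) with handles of index at least \(m\). So this boundary sphere can be moved into the collar within \(\{\phi>h\}\). As \((W,\partial W)\) is \(m\)-connected, the disk \(\gamma(0)^+\) is then homotopic, with boundary staying in \(\{\phi>h\}\), to a small disk near \(\partial W\) on which \(\phi\) is radial.

This gives a map \(Q\to E_b\) of the required form near \(s=0\) and \(s=1\). By general position we can embed the side. Its normal bundle has rank \(2n-m>m\), so there is a vector field along the side, nowhere tangent to it, on which \(d\phi>0\). We take this as the derivative in the direction of \(|y|\), and (2) holds.

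Now put the map in general position. It misses \(\Sigma_b\) and \(K_b^+\). If \(m<n-1\), it is an embedding independent of the given drains, and we are done. If \(m=n-1\), there are finitely many points where \(Q\) crosses a sheet, possibly its own. Sheets have dimension \(n\geq3\), so each such point is joined to the boundary of that sheet by an arc avoiding \(K_b^+\) and the other double points. A finger move of \(Q\) along this arc and past the boundary removes the crossing.

It remains to arrange (3). Join the tops of \(f\) to a point \(a\) of the side by a tree \(\Gamma\subset Q\). Take a vector field which is the gradient of \(\phi_b\) near \(\Sigma_b\), and which elsewhere is generic with \(d\phi>0\). By the center-stable manifold theorem, the points which do not flow to \(\partial W\) lie in countably many submanifolds of codimension at least \(m\geq2\). So we may assume that all of \(\Gamma\) flows to \(\partial W\). Since \(2+n<2n\), we may also assume that the field is nowhere tangent to \(Q\) along \(\Gamma\), and that \(\Gamma\) sweeps out an embedded \(2\)-complex which otherwise misses \(K_b^+\) and all the sheets. By sliding \(Q\) along the trajectories, we can therefore replace \(f\) by any \(\tilde f\) with \(f\leq\tilde f<0\) which differs from \(f\) only close to \(\Gamma\).

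First raise \(f\) near \(a\), keeping it radial, until \(a\) is higher than all the tops. Then apply Lemma \ref{ramps}, with \(T=0\), to a neighborhood of \(\Gamma\) in the interior of \(Q\). This removes the tops. Finally make \(f\) Morse, and reparametrize the interior of \(Q\) to move the critical points outside the radial region off the axis.
\end{proof}

\begin{theorem}\label{trading}
There is a tame fiberwise defining function on \(E\) with \(\Sigma_{n-1}=\emptyset\).
\end{theorem}

\begin{proof}
We assume \(\Sigma_{m-1}=\emptyset\) for some \(0\leq m<n\), as above, and remove \(K=\Sigma_m\). Put \(d=2n-m-1\).

Near an outlet there are normal coordinates \(u\in\R^d\) in which \(\phi=f+u_1\). Indeed, the normal bundle is trivial of rank \(d\geq2\). It has a nowhere zero section on which \(d\phi>0\) at the finitely many critical points of \(f\), and adding a large multiple of \(\nabla f\) makes \(d\phi>0\) everywhere. Also, since outlets contain no critical points of \(\phi\), a drain in \(E_b\) extends to the nearby fibers together with these coordinates and with the same function \(f\).

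Let \(\cV\) be the set of such families, over open subsets of \(B\), of finite sets of pairwise independent drains whose ponds cover \(K_b\) with their interiors. The simplices of \(\cX_b\) are the finite sets of families defined at \(b\) whose drains in \(E_b\) are all pairwise independent. This is an open condition on \(b\).

We claim that \(\cX_b\) is contractible. Let \(F\) be a finite subcomplex. For each drain \((P,Q)\) of each vertex of \(F\), push \(Q\) slightly off itself, so that it starts just outside \(P\). Replace \(P\) by an arc, close to \(P\) and missing the old curve \(\gamma\), which passes through the points of \(K_b\) in the interior of \(P\) and ends at the new outlet. Perturb these thin drains to be generic. By Lemma \ref{new-drain}, add thin drains through all the points of \(K_b\), independent of these and of each other. Then thicken all the arcs to ponds. We obtain a new vertex \(v'\) for each vertex \(v\) of \(F\), and one more vertex \(w\), such that \(\sigma\cup\sigma'\) and \(\sigma'\cup\{w\}\) are simplices for all \(\sigma\in F\). So \(F\) is null-homotopic in \(\cX_b\), which proves the claim.

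Take sets \(B_v\) from Lemma \ref{selection}. Choose \(t_v:B\to[0,1]\), supported in the interior of \(B_v\) and equal to \(1\) near a compact set \(B_v'\), so that the \(B_v'\) cover \(B\).

Next we lower \(\phi\) along each outlet until it is radial there. Let \(\zeta=\zeta_1(s)\zeta_2(|y|)\) be a cutoff function which vanishes near \(\partial Q\) and equals \(1\) outside the region where \(f\) is radial, with \(\zeta_2\) nonincreasing and equal to \(1\) near \(0\). For large \(R\), the function
\[g=(1-\zeta)f+\zeta\,(|y|^2-R)\]
is radial on \(Q\), and \(g\leq f\). Consider \(g+\mu(f-g)\), where \(\mu\) is normalized by \(\mu(0)=0\). As \(\tau\) increases from \(-\eta\), these functions decrease from \(f\) to \(g\), and they equal \(f\) near \(\partial Q\). Reparametrize this path as \(f_\tau\), \(\tau\in[0,1]\). If \(m=n-1\), condition (3) excludes all three cases of Lemma \ref{max}, so for small \(\eta\) no \(f_\tau\) has a top.

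Near each outlet of \(v\), replace \(\phi\) by
\[f_{t_v(b)\chi(|u|)}+u_1,\]
where \(\chi\) is nonincreasing, equals \(1\) near \(0\), and has very small support. By independence, the supports of these modifications are disjoint from each other, from \(K\), and from the sets \(P^+\) of the chosen drains. At a new critical point, the derivative in \(u\) gives
\[e_1+t_v\,\chi'\,\partial_\tau f_\tau\,\frac{u}{|u|}=0.\]
Since \(\chi'\partial_\tau f_\tau\geq0\), we get \(u=-|u|e_1\) and \(t_v\chi'\partial_\tau f_\tau=1\). The Hessian in the directions \(u_2,\dots,u_d\) is then \(|u|^{-1}\) times the identity, and by symmetry it has no mixed terms with the other directions. The Hessian along \(Q\) is that of some \(f_\tau\) at a critical point. Hence \(\nu\geq d-1>m\) if \(m<n-1\), and \(\nu\geq(d-1)+1=m+1\) if \(m=n-1\). So we still have \(\Sigma_m=K\).

Over \(B_v'\), the function \(\phi\) is now radial on every outlet of \(v\). Extend the disks \(\{s\}\times D^m_r\) to a foliation of a neighborhood of \(Q\) by \(m\)-disks, agreeing with the \(y\)-disks near \(s=0\). On each leaf close to \(Q\), the only critical point of \(\phi\) is a nondegenerate minimum. The Morse lemma with parameters therefore gives a tube of rank \(m\) whose base contains the axis. It agrees with the original tube near \(s=0\), and by (2) we can take \(T>\max_P\psi\) along the axis.

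By independence, these tubes, and the original tube of radius \(r\) over a small neighborhood of the ponds, fit together into a single tube. The set of tops on its base is \(K\). Each \(x\in K\) is joined through a pond and along an axis to the point \((1,0)\in Q\), which is higher than \(x\), and \(T>\psi(x)\) on this path. Lemma \ref{ramps} and \eqref{raise} now give a function with \(\Sigma_m=\emptyset\). A small perturbation makes it tame.
\end{proof}

We continue the induction for \(m\geq n\), but now the ponds drain to new local maxima placed close by. Let \(\beta\geq0\) be an even bump function with support \([-\epsilon,\epsilon]\), such that \(\beta''(0)<0\), \(\min\beta'<-1\), and \(\beta''\) has exactly one zero in \((0,\epsilon)\), which is simple. A \emph{hill} is the family of functions
\[h_t(z)=z_1+t\beta(|z|),\qquad z\in\R^k,\quad t\in[0,1].\]
Its critical points are the points of the positive \(z_1\)-axis where \(t\beta'=-1\). There are none for \(t\) below a value \(t_0\in(0,1)\), and there is a birth-death point at \(t_0\). For \(t>t_0\) there are a nondegenerate maximum and, further along the axis, a saddle of index \(k-1\). For \(t\geq t_0\) we call the unique top the \emph{summit}. Both critical values increase with \(t\).

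\begin{definition}
An \emph{adapted chart} is an open set \(O\subset E\), possibly disconnected, with a fiberwise local diffeomorphism \(q+ip:O\to\mathbb C^n\), such that \(\partial_p^2\phi>0\) and the pullback of the standard complex structure is homotopic to \(J|_O\).
\end{definition}

\begin{theorem}\label{function}
There is a tame fiberwise defining function \(\phi\), Morse on \(E_{b_0}\), with the following properties.
\begin{enumerate}[(1)]
\item \(\Sigma_{2n-1}\) is contained in an adapted chart.
\item \(\Sigma_n\) is a finite disjoint union of compact sets, near each of which \(\phi=c+h_{t(b)}(q)+|p|^2\) in this chart. Here \(c\) is a constant, \(t:B\to[0,1]\) is smooth with \(t(b_0)\in\{0,1\}\), and the set consists of one summit over each \(b\) with \(t(b)\geq t_0\).
\end{enumerate}
\end{theorem}

\begin{proof}
Start from Theorem \ref{trading}. Let \(n\leq m<2n\), and suppose that \(\Sigma_{m-1}\) lies in an adapted chart \(O\), where \(O=\emptyset\) if \(m=n\). Take a tube of rank \(m\) around the compact set \(K=\Sigma_m\setminus O\).

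An outlet of a pond \(P\) now means a point of \(\partial P\) which is regular for \(\psi\). Two drains are independent if their outlets are distinct and, in the case \(m=n\), neither outlet lies in the other pond. Define \(\cX_b\) as before, using families over balls in \(B\). We equip these with a trivialization of the \(y\)-bundle near each outlet, and with coordinates \(z\) centered there in which \(\psi=c+z_1\), with \(c\) independent of \(b\).

These complexes are contractible. For \(m>n\), a finite subcomplex lies in the star of any vertex with new outlets. For \(m=n\), the previous argument applies: move the outlets slightly, shrink the ponds to generic arcs, and add short new arcs at the points of \(K_b\). Choose \(B_v\), \(B_v'\) and \(t_v\) as before, with \(t_v(b_0)\in\{0,1\}\).

Put \(T=\psi+r^2\). Then add \(t_v(b)\beta(|z|)\) to \(\psi\) at each outlet of \(v\), where \(\beta(0)=r^2/2\). Take \(\epsilon\) so small that the supports of these hills are disjoint from each other and from \(\Sigma\) and, if \(m=n\), from the ponds of the other drains. Over \(B_v'\), the center of a hill is higher than every point of \(K\) in its pond. So Lemma \ref{ramps} applies, and we modify \(\phi\) by \eqref{raise} using the total change in \(\psi\).

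If \(m=n\), the paths can be chosen to miss all the summits. We then apply Lemma \ref{ramps} on the complement of the summits in \(Z\). Afterwards \(\Sigma_n\) consists exactly of the summits, and (2) holds with \((q,p)=(z,y)\). The later steps do not change \(\phi\) near \(\Sigma_n\), because tubes of rank greater than \(n\) do not meet it.

For every \(m\), the set \(\Sigma_{m-1}\) is unchanged. Each other point of the new \(\Sigma_m\) is arbitrarily close either to a summit or to the old set \(\Sigma_m\setminus N\). The latter is a compact subset of \(O\), disjoint from the hills. At new points close to it, the Hessian estimate of Lemma \ref{ramps} shows that \(\partial_p^2\phi\) is still positive, so we keep the old chart there. Near the summits of a hill we use the chart \((z,y)\), taking the last \(n\) of the coordinates \(y\) as \(p\). We change the sign of one of them if necessary to match the orientation of \(J\). This chart is the restriction of one with contractible domain, so its complex structure is homotopic to \(J\). Since the hills are disjoint, we obtain an adapted chart around the new \(\Sigma_m\).

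After each step, perturb \(\phi\) away from \(\Sigma_n\) to be tame, and Morse on \(E_{b_0}\).
\end{proof}

\section{A Model Near the Critical Set}\label{sec:four}

Fix \(\phi\) as in Theorem \ref{function}. Near \(\Sigma_{2n-1}\), let \(L=\{\partial_p\phi=0\}\). This is an \(n\)-dimensional submanifold with local coordinates \(q\), and we put \(f=\phi|_L\). Apply the Morse lemma in the variables \(p\) and rescale them, so that
\[\phi=f(b,q)+R|p|^2,\qquad G=\partial_q^2f+2R\cdot\mathrm{Id}>0.\]
The coordinate change can be taken to have positive definite \(p\)-derivative along \(L\), so the chart stays adapted. We may therefore assume that \(J\) is the complex structure of the chart near \(\Sigma_{2n-1}\), and we restrict \(L\) to this region.

Let \(\alpha_0=-d\phi\circ J\). In the chart,
\[\alpha_0=\partial_qf\cdot dp-2Rp\cdot dq,\qquad d\alpha_0=\sum G_{ij}\,dq_i\wedge dp_j.\]
The critical points outside \(\Sigma_{2n-1}\) are nondegenerate minima, and there \(d\alpha_0(v,Jv)=\Hess\phi(v,v)+\Hess\phi(Jv,Jv)>0\). So \(d\alpha_0\) tames \(J\) near \(\Sigma\). The Liouville field \(X\) of \(\alpha_0\) satisfies \(d\phi(X)=d\alpha_0(X,JX)\), which gives the Weinstein inequality near \(\Sigma\). In the chart,
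\begin{equation}\label{field}
X=(G^{-1}\partial_qf,\;2R\,G^{-1}p).
\end{equation}
Thus \(X\) is tangent to \(L\) and increases \(|p|^2\) off \(L\). Also \(\alpha_0|_L=0\), so away from \(\Sigma\) the levels of \(f\) are Legendrian.

\begin{definition}
A \emph{formal solution} is a pair of a \(1\)-form \(\alpha\) and a \(2\)-form \(\omega\), equal to \((\alpha_0,d\alpha_0)\) near \(\Sigma\), such that \(d\phi\wedge\alpha\wedge\omega^{n-1}>0\) off \(\Sigma\). It is \emph{genuine} where \(\omega=d\alpha\).
\end{definition}

Our initial formal solution is \((\alpha_0,\omega_0)\), where \(\omega_0\) tames \(J\) and equals \(d\alpha_0\) near \(\Sigma\). It suffices to deform it to a solution \(\alpha\) which is genuine everywhere. Indeed, for large \(\kappa\) the forms \(\omega+\kappa\,d\phi\wedge\alpha\) are nondegenerate throughout the deformation. The first of them tames \(J\), and the last is \(e^{-\kappa\phi}d\lambda\) for \(\lambda=e^{\kappa\phi}\alpha\). The Liouville field of \(\lambda\) increases \(\phi\) off \(\Sigma\), and equals \(X/(1+\kappa\,d\phi(X))\) near \(\Sigma\). So \((\lambda,\phi)\) is a fiberwise Weinstein structure.

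Off \(\Sigma\), a formal solution is the same up to contractible choice as a smooth family of almost contact structures on the levels of \(\phi\). Likewise a genuine solution is a family of contact structures. For a genuine \(\alpha\), the \emph{characteristic line field} \(\ker(\alpha\wedge d\alpha^{n-1})\) is the direction of the Liouville field, and flows along it preserve \(\ker\alpha\).

We now choose a compact set \(A\) near which the solution will be prescribed. It is a union of three kinds of \emph{pieces}. Each piece has an \emph{entrance level}, and is invariant under the backward flow of \(X\) until this level is reached. All the pieces will lie in the region where \(\omega_0=d\alpha_0\).

\emph{Births.} Consider one of the hills in Theorem \ref{function}(2). Let \(\sigma(t)\) be the height of its summit, and put \(a=\sigma(t_0)\). Choose \(\eta>0\) small, and then \(t_1\in(t_0,1)\) close to \(t_0\). The piece \(H\) consists of the points over \(\{t_0\leq t\leq t_1\}\) with \(\phi\geq a-\eta\) which flow into the summit or the saddle. Its entrance level is \(a-\eta\), and it lies in \(L\) by \eqref{field}. Near the birth, \(h_t\) is equivalent up to a constant to \(q_1^3-sq_1-|q'|^2\), whose level \(-\eta\) is a graph over \(q'\) for small \(s\). So \(H\) meets its entrance level inside a smooth family of Legendrian disks \(D_b\subset L\) which miss \(\Sigma\). We choose the entrance levels of different hills to be distinct.

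\emph{Stable sets.} Extend \(X\) to \(E\) so that \(d\phi(X)>0\) off \(\Sigma\). Let \(c_i=c_0+i\delta\), where these numbers differ from \(0\) and from the levels \(a-\eta\). The piece \(S_i\) consists of the points with \(\phi\geq c_i\) which flow into a critical point of height at most \(c_{i+2}\). It is compact, and its entrance level is \(c_i\).

As \(\delta\to0\), the diameters of the trajectories in \(S_i\) tend uniformly to zero, because a limit of them is a connected subset of a finite set \(\Sigma_b\). So \eqref{field} gives \(S_i\subset L\cup\Sigma\) for small \(\delta\). We also take \(\delta\) so small that \(3\delta<\eta\), that the disks \(D_b\) miss all the \(S_i\), and that for \(t\geq t_1\) the stable manifold of a summit meets each level in \([\sigma(t)-3\delta,\sigma(t))\) in an \((n-1)\)-sphere.

\emph{Columns.} A standard loose chart \cite[Section 2]{CE2} is a convex box in the standard contact space \(\R^{2n-1}\), together with a certain smoothly unknotted Legendrian disk. There is a smooth isotopy, fixed near this disk, which shrinks the box into any given neighborhood of the disk. Combining it with the Legendrian neighborhood theorem, we can identify an arbitrarily thin ball around any Legendrian disk with a loose chart, by a diffeomorphism which is contact near the disk. The contact structure obtained on the ball is homotopic to the original one, relative to a neighborhood of the disk.

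For each hill, the part of the \(q_1\)-axis just before the summit is a trajectory in the interior of the stable set of the summit in \(L\), for all \(t\in[t_0,1]\). Close to it choose \(M\) disjoint small \((n-1)\)-disks of trajectories in \(L\) which converge to the summit, depending smoothly on \(t\). Around each put a thin loose chart as above, and transport it along \(X\). The resulting \emph{column} ends at height \(\sigma(t)-\delta/2\). It has one piece over \(\{t_0\leq t\leq t_1\}\), with entrance level \(a-\eta\). For each \(i\) it has one piece over
\[V_i=\{b: t(b)\geq t_1,\ c_{i+1}\leq\sigma(t(b))\leq c_{i+2}\},\]
with entrance level \(c_i\). We take \(M\) larger than \(\dim B+1\) times the number of entrance levels in \([\min\phi-2\delta,0]\), since some columns will be discarded.

Let \(A\) be the union of all the pieces, and let \(A_{<c}\) be the union of those with entrance level below \(c\). Deform the initial formal solution, keeping it fixed near \(L\cup\Sigma\), so that it induces the contact structure of the loose chart near each column. We call the result the \emph{model}. It is genuine near \(A\), and its characteristic line field there is spanned by \(X\).

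\section{The H-Principle for Weinstein Structures}\label{sec:five}

We use two known \(h\)-principles, in a contact manifold of dimension \(2n-1\geq5\). The first is Gromov's theorem that isotropic embeddings of manifolds of dimension less than \(n-1\) satisfy the parametric, relative and \(C^0\)-dense \(h\)-principle \cite[Theorem 12.4.1]{EM}. The second is Murphy's theorem \cite[Theorem 1.3]{Mu}, in the relative form given in \cite[Theorem 2.8]{CM}. It concerns a \(D^j\)-family of neat formal Legendrian embeddings of a compact connected manifold \(\Lambda\), which has a fixed loose chart, is genuine over \(\partial D^j\), and is genuine and constant near \(\partial\Lambda\). It says that such a family is homotopic, relative to \(\partial D^j\) and \(\partial\Lambda\), to a family of Legendrian embeddings.

Let \((Y,\xi)\) and \((Y',\xi')\) be contact manifolds of dimension \(2n-1\), and let \(C_0\subset C\subset Y'\) be compact. A \emph{formal contact embedding} near \(C\) is an embedding \(e\) of a neighborhood of \(C\) in \(Y\), with a homotopy of almost contact structures from \(e^*\xi\) to \(\xi'\). It is \emph{genuine} where the homotopy is constant.

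\begin{lemma}\label{germs}
Consider a \(D^j\)-family of formal contact embeddings near \(C\), genuine near \(C_0\) and near \(\partial D^j\). It can be deformed, relative to \(C_0\) and \(\partial D^j\), to a genuine family if \(C\) is the union of \(C_0\) and one of the following.
\begin{enumerate}[(a)]
\item The box of a loose chart, disjoint from \(C_0\).
\item A compact Legendrian \(\Lambda\), such that \(F=\Lambda\cap C_0\) is a submanifold of codimension zero and every component of \(\Lambda\setminus F\) meets \(\partial\Lambda\).
\item A Legendrian sphere \(\Lambda\), such that the components of \(C_0\) which meet it are disjoint loose charts for \(\Lambda\), and there is at least one of them. In this case one chart is omitted from \(C_0\) and \(C\) in the conclusion.
\end{enumerate}
The deformation takes place in any given neighborhood of the image of the added set, together with its charts in case (c).
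\end{lemma}

\begin{proof}
In case (a), contract the box by contact dilations. This shows that the spaces of genuine and formal embeddings are both equivalent to the contact frame bundle of the target.

For the other cases, recall that by the isotropic neighborhood theorem a germ of contact embedding along an isotropic submanifold is equivalent to an isotropic embedding with an identification of conformal symplectic normal bundles. The same is true formally. In case (b), \(\Lambda\) is obtained from \(F\) by attaching handles of index less than \(n-1\). Gromov's theorem makes the family genuine near their cores. Now precompose with the contact lift to \(J^1\Lambda\) of an isotopy which compresses \(\Lambda\) close to the union of \(F\) and the cores. This isotopy is fixed near \(F\), and we cut it off in the neighborhood of \(\partial D^j\) where the family is already genuine.

In case (c), use contact isotopy extension to make the charts independent of the parameter. Remove small neighborhoods of all but one of them. The rest of the sphere is connected because \(n\geq3\), so Murphy's theorem applies with the remaining chart.
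\end{proof}

The next lemma lets us pass an entrance level.

\begin{lemma}\label{entrance}
Let \(c\) be an entrance level, and put \(Y=\phi^{-1}(c)\setminus\Sigma\), \(C=A\cap\phi^{-1}(c)\) and \(C_0=A_{<c}\cap\phi^{-1}(c)\). Let \(\xi\) be a fiberwise contact structure on \(Y\). Suppose we are given a homotopy of almost contact structures near \(C\) from \(\xi\) to the model, constant near \(C_0\). Regard this as a formal contact embedding of the model in \((Y,\xi)\). After discarding at most \(\dim B+1\) columns of each hill, it can be deformed relative to \(C_0\) to a genuine one.
\end{lemma}

\begin{proof}
The critical points on this level lie in \(C_0\), so all modifications take place in a compact subset of \(Y\). In each step below we triangulate \(B\) finely. By Gray's theorem, the relevant parts of the source and the target are then constant over each simplex. We apply Lemma \ref{germs} by induction over the skeleta, extending each deformation by isotopy extension and homotopy extension.

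Suppose first that \(c=a-\eta\). The new part of \(C\) lies in the union of the disks \(D_b\) and the boxes of the columns, and this union misses \(C_0\). Apply (a) to the boxes and then (b) to the disks.

Now let \(c=c_i\). For each hill and each \(b\in V_i\), the stable manifold of the summit meets the level in a sphere, and the columns are loose charts for it. If \(t(b)=t_1\) or \(\sigma(t(b))=c_{i+1}\), then the sphere and its charts lie entirely in \(C_0\), so the embedding is already genuine on them for nearby parameters. For all other \(b\in V_i\), they are disjoint from \(C_0\). Apply (a) to the boxes and then (c) to the spheres. This uses up one column for each dimension of simplices.

Let \(C_1\) be the union of \(C_0\) with these spheres and boxes, enlarged by a small closed neighborhood in \(C\) near which the embedding is still genuine. Let \(K\) be the closure of \(C\setminus C_1\). It is a compact subset of the Legendrian \(\Lambda=L\cap Y\), and we claim that each \(K_b\) has empty interior in \(\Lambda_b\).

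A point of \(S_i\) on this level which flows into a summit lies in \(H\), in \(S_{i-1}\), or in one of the spheres. So the points of \(K\) flow into critical points with \(\nu>n\). At such a point, the linearization \(G^{-1}\partial_q^2f\) of \(X|_L\) has a positive eigenvalue. By the center-stable manifold theorem its stable set has measure zero in \(L_b\). This set is invariant under the flow, so it also meets \(\Lambda_b\) in measure zero, and the claim follows.

Put \(k=\dim B\). Choose compact neighborhoods \(F^0\Supset\dots\Supset F^{k+1}\) of \(K\cap C_1\) in \(\Lambda\), near which the embedding is genuine. Choose \(\rho>0\) so that each \(F^j\) contains the fiberwise \(3\rho\)-neighborhood of \(F^{j+1}\). By the claim and compactness, there are compact neighborhoods \(N^0\Supset\dots\Supset N^{k+1}\) of \(K\) in \(\Lambda\) such that no fiber of \(N^0\) contains a ball of radius \(\rho\), and \(N^0\cap C_1\subset F^{k+1}\).

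Over a sufficiently small \(j\)-simplex we can choose constant submanifolds \(F\) and \(N\) of codimension zero, with transverse boundaries, such that \(N^{j+1}\subset N\subset N^j\), and such that \(F\) contains \(F^{j+1}\) and lies in its \(\rho\)-neighborhood. A component of \(N\setminus F\) which does not meet \(\partial N\) is a component of \(\Lambda_b\setminus F\) containing no \(\rho\)-ball. It therefore lies within \(\rho\) of \(F\), and so in \(F^j\). Add these components to \(F\).

Inductively, the embedding has not been changed near \(F^j\), and over the boundary of the simplex it is genuine near \(N^j\). So (b) applies to \(N\cup F\) relative to \(F\). At the end the embedding is genuine near \(K\cup C_1=C\).
\end{proof}

Between entrance levels there is no obstruction.

\begin{lemma}\label{climb}
Let \(c<c'\leq0\), and suppose that \([c,c')\) contains none of the levels \(c_i\) and \(a-\eta\). Consider a formal solution which is genuine near \(\{\phi\leq c\}\) and equals the model near \(A\cap\{\phi\geq c\}\). It is homotopic, relative to a neighborhood of \(A'=\{\phi\leq c\}\cup A_{<c}\), to one which is genuine near \(\{\phi\leq c'\}\).
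\end{lemma}

\begin{proof}
Choose a vector field \(X'\) which increases \(\phi\) off \(\Sigma\) and equals the Liouville field of \(e^{\kappa\phi}\alpha\) near \(A'\). The set \(A'\) is invariant under its backward flow. Take \(c''\) slightly above \(c'\), adding an exterior collar if \(c'=0\). If \(c_i\) is the last of these levels below \(c\), then \(c''<c_{i+2}\) and \(S_i\subset A'\). Hence \(A'\) contains every point whose forward trajectory stays in \(\{\phi\leq c''\}\).

By compactness, the backward flow for a long time \(s\) carries \(\{\phi\leq c''\}\) into the open set where \(X'\) is the Liouville field. Let \(N\) be the union of the image of \(\{\phi<c''\}\) and the backward trajectories of length \(s\) from a very small neighborhood of \(A'\) in \(\{\phi<c''\}\). Then \(N\) is backward invariant and lies in that open set, so the flow preserves \(\ker\alpha\) on \(N\setminus\Sigma\). Transporting \(\ker\alpha\) by the forward flow gives a genuine solution on \(\{\phi<c''\}\), which we can take to equal \(\alpha\) near \(A'\).

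The flow also shows that the inclusion of \(N\setminus\Sigma\) in \(\{\phi<c''\}\setminus\Sigma\) is a homotopy equivalence. So the new solution is homotopic to the old one relative to a neighborhood of \(A'\). Cut off this homotopy between \(c'\) and \(c''\).
\end{proof}

\begin{proof}[Proof of Theorem A]
For increasing values of \(c\), we deform the model to a formal solution which is genuine near \(\{\phi\leq c\}\) and equals the model near \(A\cap\{\phi\geq c\}\). For \(c<\min\phi\) there is nothing to do.

Suppose this has been achieved for \(c\), and let \(c'\) be the next entrance level. Lemma \ref{climb} gives a solution which is genuine near \(\{\phi\leq c'\}\), with contact structures \(\xi\) on the levels. It also gives a homotopy back to the previous solution, constant near \(A_{<c'}\). The structures \(\xi\) are invariant under the flow along \(X\) near \(A_{<c'}\cap\phi^{-1}(c')\). By reparametrizing the height elsewhere, we may assume this near the whole level \(c'\), and we use this flow to identify nearby levels.

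Apply Lemma \ref{entrance} at \(c'\). It gives an isotopy \(\Psi_s\) of the level, with compact support disjoint from \(A_{<c'}\), such that \(\Psi_1^*\xi\) agrees with the model near \(A\). Take it to be stationary near \(s=0\) and \(s=1\). For small \(\epsilon\), put the contact structure \(\Psi_s^*\xi\) on the level \(c'+s\epsilon\). The resulting solution is genuine near \(\{\phi\leq c'+\epsilon\}\), is unchanged near \(A_{<c'}\), and agrees with the model near \(A\cap\phi^{-1}(c'+\epsilon)\).

The deformation in Lemma \ref{entrance} is through formal contact embeddings. So the homotopy back to the model can now be taken to be constant near \(A\cap\phi^{-1}(c'+\epsilon)\). By homotopy extension we restore the model near \(A\cap\{\phi\geq c'+\epsilon\}\), and this completes the step. After finitely many steps, and a last application of Lemma \ref{climb}, the solution is genuine on \(E\). As explained in Section \ref{sec:four}, it gives the required Weinstein structures.

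It remains to check flexibility over \(b_0\), where \(\phi\) is Morse. A critical point of index \(n\) is a summit with \(t=1\), of some height \(\sigma\in[c_{i+1},c_{i+2}]\). At least one of its columns has not been discarded, and it gives a loose chart for the attaching sphere in the level \(\sigma-\delta/2\). The stable manifolds of the other critical points of height at most \(\sigma\) meet this level in \(S_i\subset L\cup\Sigma\), so they miss the chart. The Liouville flow therefore carries the chart to every higher level below \(\sigma\), and the charts of different summits are disjoint. Thus the attaching spheres of index \(n\) form a loose link just below each critical level, which is the definition of flexibility.
\end{proof}

\begin{remark}\label{no-Morse}
Degenerate critical points cannot be avoided, even for trivial bundles. Let \(W=S^n\times D^n\) and \(B=S^2\). Trivialize \(TW\), and let \(J\) be given by a generator of \(\pi_2(SO(2n)/U(n))\). Since \(W\) is \(2\)-connected, \(c_1(J)\) takes the value \(\pm2\) on every section of \(B\times W\). If all the \(\phi_b\) were Morse, then \(H_n(W)\neq0\) would give a section consisting of critical points of index \(n\). Their stable subspaces would form a Lagrangian subbundle, forcing \(c_1\) to vanish on this section.
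\end{remark}

\section{Applications to Contactomorphism Groups}\label{sec:six}

Let \(W\) be a flexible Weinstein domain of dimension at least \(6\), with contact boundary \((Y,\xi)\). Let \(\mathcal J(W)\) be the space of almost complex structures on \(W\), based at a compatible one. The group \(\Diff(W)\) of all diffeomorphisms acts on it.

\begin{theorem}\label{boundary}
Let \(k\geq0\). If a class in \(\pi_k\Diff(W)\) has trivial image in \(\pi_k\mathcal J(W)\), then its restriction to \(\pi_k\Diff(Y)\) comes from \(\pi_k\Cont(Y,\xi)\).
\end{theorem}

\begin{proof}
Use the class to clutch a \(W\)-bundle over \(S^{k+1}\). A null-homotopy in \(\mathcal J(W)\) gives a fiberwise almost complex structure, equal to the given one over the base point \(b_0\). Theorem A gives a fiberwise Weinstein structure which is flexible over \(b_0\). Flexible Weinstein structures in dimension at least \(6\) whose symplectic forms are homotopic through nondegenerate forms are Weinstein homotopic \cite[Chapter 14]{CE}. So the induced contact structure on \(\partial E_{b_0}\) is homotopic to \(\xi\) through contact structures. After inserting this homotopy near \(b_0\), the boundary bundle has a fiberwise contact structure equal to \(\xi\) over \(b_0\). By Gray's theorem, its classifying map has a based lift to \(B\Cont(Y,\xi)\).
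\end{proof}

The case \(k=0\) already follows from \cite{CE}. Bowden and Crowley \cite{BC} use that one-parameter argument to construct loops of contact structures.

\begin{proof}[Proof of Theorem B]
A family of concordances of \(S^{2n-1}\) extends by the identity to a family of diffeomorphisms of \(D^{2n}\) fixed near the origin. Evaluation at the origin is a homotopy equivalence on \(\mathcal J(D^{2n})\), so the image of this family in \(\pi_k\mathcal J(D^{2n})\) is trivial. The standard ball is flexible, so Theorem \ref{boundary} applies.
\end{proof}

Watanabe \cite{Wa} used trivalent graphs with \(2j\) vertices to construct classes in \(\pi_{j(d-3)}B\Diff_\partial(D^d)\otimes\Q\), which are detected by Kontsevich's characteristic classes. Botvinnik and Watanabe \cite{BW} proved that these classes lift to the classifying space of the concordance group of \(D^d\). Since \(\Diff(S^d)\simeq O(d+1)\times\Diff_\partial(D^d)\), Theorem B gives the following.

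\begin{corollary}\label{graphs}
For odd \(d\geq5\), each of Watanabe's nonzero graph classes is the image of a nonzero class in \(\pi_{j(d-3)}B\Cont(S^d,\xi_{\mathrm{std}})\otimes\Q\).
\end{corollary}

Theorem A is an existence statement. We have not shown that the families it produces are unique up to homotopy, so it does not decide the conjecture of \cite{CE2} on the space of flexible structures. Nor have we made the complex structures integrable. It is natural to ask whether the same bundles carry fiberwise Stein structures.

\end{document}
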